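\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\hh}{{\mathrm h}}
\newcommand{\leads}{\rightsquigarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\diver}{\mathop{\rm div}\nolimits}
\newcommand{\rot}{\mathop{\rm rot}\nolimits}
\newcommand{\SVect}{\text{\upshape SVect}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Chain mixing of the 3D Euler equation]{Chain mixing and first integrals of\\ the 3D Euler equation in the energy norm}
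\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on the 3-torus any two smooth divergence-free fields with the same energy and momentum are joined by a finite chain of smooth solutions of the unforced Euler equation, in which the sum of the $L^2$ jumps between consecutive solutions is arbitrarily small. This remains true if the jumps are measured with an arbitrary modulus of continuity. Consequently, every first integral and every Lyapunov function that is uniformly continuous in $L^2$ on bounded sets is a function of the energy and the momentum. Moreover, any flow can be turned into any other one with the same energy and momentum by a force which is arbitrarily small in $L^1_tL^2_x$. The main ingredients are exact solutions that permute and collide the layers of a shear flow, and a Newton scheme that follows a subsolution by means of finely laminated analytic solutions.
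\end{abstract}

\maketitle

\section{Introduction}

Statistical theories of an ideal fluid assume that the Euler flow spreads over a level set of its known integrals of motion. In smooth topologies this is false. In 2D there are wandering solutions~\cite{Na91}. In 3D, Khesin, Kuksin and Peralta-Salas found open sets of velocity fields that never visit each other~\cite{KKP14}, and then showed that such sets occur arbitrarily close to nondegenerate shear flows~\cite{KKP20}. Cardona and Torres de Lizaur~\cite{CT} lowered the topology to $C^1$, solving a problem from~\cite{KMS}, and constructed new first integrals which are continuous in $C^{1,s}$ on open regions of the phase space. All these three-dimensional obstructions to mixing are invariants of the vorticity, which the energy norm does not control. It is natural to ask whether some other conserved or monotone quantity takes their place in that norm. In this paper we prove that on the 3-torus there is no uniformly continuous one.

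We consider the unforced Euler equation on $\T^3=\R^3/\Z^3$,
\begin{equation}\label{euler}
\p_tu+u\cdot\nabla u=-\nabla p\,,\qquad \diver u=0\,,
\end{equation}
and denote by $\SVect(\T^3)$ the space of smooth divergence-free fields and by $\|\cdot\|$ the $L^2$ norm. Smooth solutions conserve the energy $E(u)=\frac12\|u\|^2$ and the momentum $\int u\,dx$. They exist locally in time and may become singular~\cite{ABC}. We call a smooth solution of~\eqref{euler} on a compact time interval an \emph{arc}.

\begin{theorem}\label{T:integrals}
Let $F:\SVect(\T^3)\to\R$ be uniformly continuous in the $L^2$ norm on $L^2$-bounded sets. If $F$ is constant, or merely non-increasing, along every arc, then $F$ is a function of the energy and the momentum.
\end{theorem}

No algebraic structure, differentiability or invariance under diffeomorphisms is required of $F$. The continuity in $L^2$ cannot be replaced by continuity in $H^{1/2}$, because of the helicity.

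Theorem~\ref{T:integrals} follows from a mixing property. A \emph{modulus} is a continuous, concave, increasing function $m$ on $[0,\infty)$ with $m(0)=0$ and $m(r)\ge r$. A \emph{chain} from $u$ to $u'$ is a finite sequence of arcs $u^j$, defined on $[0,T_j]$, $1\le j\le N$. Its \emph{jumps} are
\[
\eps_0=\|u-u^1(0)\|,\qquad \eps_j=\|u^j(T_j)-u^{j+1}(0)\|,\qquad \eps_N=\|u^N(T_N)-u'\|,
\]
its \emph{duration} is $\sum T_j$, and its \emph{cost} is $\sum m(\eps_j)$. The empty chain has the single jump $\|u-u'\|$.

\begin{theorem}\label{T:main}
Let $u_0,u_1\in\SVect(\T^3)$ have the same energy and the same momentum. For every modulus $m$, every $\eps>0$ and every sufficiently large $T$ there is a chain from $u_0$ to $u_1$ of duration $T$ and cost less than $\eps$.
\end{theorem}

In other words, the jumps can be made as small as we wish \emph{in comparison with their number}, and still all the information on the initial field except its energy and momentum can be erased. For $m(r)=r$ this is a mixing form of Easton's strong chain transitivity~\cite{Ea}. For arbitrary $m$ it is a uniform version of Auslander's generalized recurrence~\cite{Au}. The case $m(r)=r$ also gives the exact price of changing a flow by an external force.

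\begin{corollary}\label{C:force}
Let $u_0,u_1\in\SVect(\T^3)$ have momenta $c_0,c_1$, and let $r_i=\|u_i-c_i\|$. Then
\[
\inf\int_0^T\|f(t)\|\,dt=\big(|c_1-c_0|^2+(r_1-r_0)^2\big)^{1/2},
\]
where the infimum is over all $T>0$ and all smooth solutions of the Euler equation with a force $f$ such that $u(0)=u_0$ and $u(T)=u_1$.
\end{corollary}

In particular, only the constant flows are stable in the energy norm under forces that are small in $L^1_tL^2_x$. We stress that we do \emph{not} prove topological mixing in $L^2$, which would mean that a single arc suffices in Theorem~\ref{T:main}. Nor do we treat first integrals that are continuous but not uniformly so.

The closest earlier work is due to Shnirelman~\cite{Sh99}. He showed that steady plane flows can be transformed into each other by forces that are arbitrarily small in $L^1_tL^2_x$, subject to the conservation of energy and momentum. His idea of transposing and colliding the layers of a parallel flow is the model for Section~\ref{S:shear}. Here these operations have to be carried out by unforced solutions, and the main difficulty is to pass from shear flows to arbitrary three-dimensional fields, whose own evolution is unknown and may blow up. The controllability theorems of Agrachev--Sarychev type, see~\cite{AS,Ne}, concern forces with few Fourier modes and no restriction on their size. First integrals have been classified under structural assumptions: Serre~\cite{Se} treated integrals of densities depending on the velocity and its gradient, and Enciso, Peralta-Salas and Torres de Lizaur~\cite{EPT} treated regular integral invariants of volume-preserving diffeomorphisms.

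The proof has two levels. First, in Section~\ref{S:shear}, we show that all shear flows with given energy and momentum are joined by chains of arbitrarily small cost. After rescaling, these chains take a negligible time and can be run simultaneously in many small cubes (Section~\ref{S:chains}). Hence a field which looks locally like a fine shear flow, a \emph{laminate}, can be replaced by any other laminate with the same mean velocity and the same local energy.

Second, in Section~\ref{S:lam}, we let laminates evolve by the exact equation for a short time that does not depend on their frequency. By resetting the laminate between these evolutions we control the Reynolds stress and the energy flux. A Newton iteration removes the discretization error completely, which is what allows an arbitrary modulus. In this way we follow a subsolution in the sense of De Lellis and Sz\'ekelyhidi~\cite{DS}. In Section~\ref{S:proof} we construct a subsolution that starts near any given field and moves almost all the energy of its non-constant part into oscillations. We also use the flows with a passive third component and the oscillating shear flows of DiPerna and Majda~\cite{DM}. Large amplitude oscillations of the kind used here were studied by Cheverry~\cite{Ch}.

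{\it Notation.} We write $e_1,e_2,e_3$ for the standard basis, $\PP$ for the Leray projector, and $\av{\cdot}$ for the mean over a phase $\theta\in\T=\R/\Z$. The plane $\R^2$ is identified with the span of $e_1,e_2$. The frequency $\la$ is a positive integer.

\section{Chains and their localization}\label{S:chains}

\subsection{The cost of a transition}
From now on we fix a modulus $m$. It is subadditive, and $m(Cr)\le Cm(r)$ for $C\ge1$. For $u,u'\in L^2(\T^3;\R^3)$ let $d(u,u')$ be the infimum of the costs of chains from $u$ to $u'$. Since $-u(-t)$ is a solution together with $u(t)$, we have
\begin{equation}\label{dprop}
\begin{gathered}
d(u,u'')\le d(u,u')+d(u',u''),\qquad d(u,u')\le m(\|u-u'\|),\\ d(u,u')=d(-u',-u).
\end{gathered}
\end{equation}
We write $u\leads u'$ if $d(u,u')=0$. This relation is transitive and closed in $L^2\times L^2$. It implies that $u$ and $u'$ have the same energy and momentum.

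\subsection{Linked pairs}
To run different chains in different places at the same time, we need chains with a common timetable. A set of smooth solutions $(U,P)$ of the Euler equation on $[0,T]\times\R^3$ is called \emph{bounded} if $U=\rot A$, where $A$, $P$ and each of their derivatives are bounded uniformly over the set. For example, a smooth periodic solution with zero mean forms a bounded set. For a field $U$ on $\R^3$ let $[U]_K$ be the supremum of the root mean square of $U$ over all cubes of side at least $K$.

\begin{definition}\label{D:linked}
A set $\cP$ of pairs of bounded measurable fields on $\R^3$ is \emph{linked} if for every $\eps>0$ there are $K$, $N$, bounded sets $\mathcal U_1,\dots,\mathcal U_N$ of solutions of durations $T_1,\dots,T_N$, and numbers $\eps_0,\dots,\eps_N$ with $\sum m(\eps_j)<\eps$, with the following property. Each pair in $\cP$ is joined by a chain whose $j$-th arc lies in $\mathcal U_j$ and whose $j$-th jump, measured by $[\,\cdot\,]_K$, is at most $\eps_j$.
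\end{definition}

The following properties are immediate.
\begin{enumerate}
\item[(L1)] A linked set remains linked if we add the pair $(0,0)$, add the images of its pairs under all rigid motions, multiply all fields by a positive constant, or replace each $(U,U')$ by $(-U',-U)$.
\item[(L2)] If $\cP$ and $\cP'$ are linked, so is the set of $(U,U'')$ such that $(U,U')\in\cP$ and $(U',U'')\in\cP'$ for some $U'$.
\item[(L3)] Suppose that for every $\delta>0$ the pairs of $\cP$ are $\delta$-close, in some $[\,\cdot\,]_K$, to pairs of a linked set. Then $\cP$ is linked.
\item[(L4)] A finite union of linked sets is linked if all their fields belong to a bounded set of stationary solutions. Indeed, the chains can be run one after another while the remaining pairs wait.
\end{enumerate}

For each $\la$ we divide $\T^3$ into $\lceil\la^{2/3}\rceil^3$ equal cubes $Q$, with centres $x_Q$.

\begin{lemma}\label{L:patch}
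Let $\cP$ be linked, $v\in\SVect(\T^3)$ and $\eps>0$. There is $T$ such that, for any choice of pairs $(U_Q,U'_Q)\in\cP$ for each $\la$ and $Q$,
\[
\limsup_{\la\to\infty}\,d\Big(v+\sum_Q1_Q\,U_Q(\la x),\ v+\sum_Q1_Q\,U'_Q\big(\la x-Tv(x_Q)\big)\Big)\le\eps .
\]
\end{lemma}

\begin{proof}
Take the data of Definition~\ref{D:linked}, and put $T=\sum T_j$ and $v_Q=v(x_Q)$. We multiply space and time by $\la$, and so work on the torus $\R^3/\la\Z^3$, with coordinate $y$. The cubes now have side of order $\la^{1/3}$. Fix $\delta>0$ and cutoffs $0\le\chi_Q\le1$, supported in $Q$ and equal to $1$ outside a fraction $\delta$ of $Q$, with $\nabla^n\chi_Q=O(\la^{-n/3})$.

Fix $j$. Let $(\rot A_Q,P_Q)$ be the $j$-th arc of the chain attached to $Q$, translated by $(T_1+\dots+T_{j-1})v_Q$. For $0\le t\le T_j$ set
\[
\bar u=v(y/\la)+\sum_Q\rot\big[\chi_QA_Q(\chi_Qt,y-tv_Q)\big],\qquad
\bar p=\sum_Q\chi_Q^2P_Q(\chi_Qt,y-tv_Q).
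\]
If $U$ is a solution and $\chi$ is a constant, then $v_Q+\chi U(\chi t,y-tv_Q)$ is again a solution. Therefore each term of $f=\p_t\bar u+\bar u\cdot\nabla\bar u+\nabla\bar p$ contains a derivative of $\chi_Q$, a derivative of $v(y/\la)$, or the factor $v(y/\la)-v_Q=O(\la^{-2/3})$. Thus $f$ and its derivatives are $O(\la^{-1/3})$. The torus has volume $\la^3$, so $\|f\|_{W^{2,10}}=O(\la^{-1/30})$.

Let $\bar u+w$ be the exact solution with $w(0)=0$. The Sobolev and Calder\'on--Zygmund constants of $\R^3/\la\Z^3$ are bounded for $\la\ge1$, and $\bar u$ is bounded in $C^3$. So the usual commutator and pressure estimates give
\[
\tfrac{d}{dt}\|w\|_{W^{2,10}}\le C\big(\|w\|_{W^{2,10}}+\|w\|_{W^{2,10}}^2+\|f\|_{W^{2,10}}\big),
\]
with $C$ independent of $\la$. For large $\la$ the solution is therefore smooth on $[0,T_j]$, by~\cite{BKM}, and $w\to0$ uniformly.

Scaling back, we obtain $N$ arcs on $\T^3$. They form a chain between the two given fields whose jumps are at most $\eps_j+C\sqrt\delta+o(1)$. Since $N$ does not depend on $\delta$, it remains to let $\delta\to0$.
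\end{proof}

\section{Shear stationary solutions on the 3-torus}\label{S:shear}

A profile $W\in L^2(\T;\R^2)$ defines the shear flow $W(x_3)$, which is stationary. The \emph{law} of $W$ is the image of the Lebesgue measure under $W$. We use repeatedly that a solution of the 2D Euler equation, together with a passive scalar as the third component, is a solution of~\eqref{euler}.

\subsection{Permutations of layers}

\begin{lemma}\label{L:perm}
Let $W,W'\in L^2(\T;\R^2)$ have the same law. Then:
\begin{enumerate}
\item $W(x_3)\leads W'(x_3)$.
\item If the profiles are bounded with zero mean, and $I\subset(0,\infty)$ is compact, then the set of pairs $\big(W(sy_3+\theta),W'(s'y_3+\theta')\big)$ with $s,s'\in I$ and $\theta,\theta'\in\R$ is linked.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $h>0$ and a list $w_1,\dots,w_N\in\mathbb Q^2$. Cut $\R$ into blocks of length $Nh$, and each block into $N$ layers of thickness $h$. A \emph{word} is a profile on $\R$ that takes, on the layers of each block, the values $w_1,\dots,w_N$ in some order. We claim that if $\sum w_i=0$, then the set of all pairs of words is linked. We also claim that if $Nh=1$, then any two $1$-periodic words are related by $\leads$, whatever the sum.

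Every permutation is a subproduct of one fixed product of adjacent transpositions. By (L2) it is thus enough to treat the following operation. Given $i$ and two values $a\ne b$, exchange the layers $i$ and $i+1$ of a word $w$ in an arbitrary set of blocks where they carry $a$ and $b$.

Put $e=(a-b)/|a-b|$, $e'=e_3\times e$ and $\eta=e'\cdot y$. As $e'$ has a rational direction, the $\Z^2$-periodic functions of $\eta$ are those with a certain period $\ell$. Let $w_\delta$ be a mollification of $w$ at scale $\delta$. From each selected double layer remove margins of width $\delta$, and consider in what remains a rectangle of width $\ell$ in the $(\eta,y_3)$-plane. There $w_\delta\cdot e'$ equals the constant $c=a\cdot e'=b\cdot e'$.

Let $\psi$ be a radial function supported in a disc inside this rectangle. Then
\[
(w_\delta\cdot e')\,e'+\sigma\nabla^\perp\psi(\eta-ct,y_3),
\]
with the vortex repeated $\ell$-periodically in each selected double layer, solves the 2D Euler equation with a bounded pressure. We take $w_\delta\cdot e$ as the initial passive component. In the frame moving with speed $c$, after the time $1/\sigma$, this component has been moved by the time-one map of $\psi$ in each rectangle, and is unchanged elsewhere. We can continue with another radial function, at the price of a jump $O(\sigma)$.

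The half-turn of the rectangle about its centre is approximated in measure by the time-one map of a compactly supported stream function: take centrally symmetric level curves, most of them of period $2$. This stream function is a $C^2$-limit of finite sums of radial ones, as one sees by mollifying with a radial kernel and taking Riemann sums. By the Lie--Trotter formula, its time-one map is a uniform limit of compositions of time-one maps of radial functions. Hence there is $n=n(\delta)$ such that $n$ arcs as above exchange the layers, with two jumps $O(\sqrt\delta)+O(\sigma)$ and $n-1$ jumps $O(\sigma)$. We choose $\delta$ small and then $\sigma$ small.

The arcs are periodic in $\eta$, and the stirring preserves the momentum of each double layer. So if $\sum w_i=0$, their averages in $\eta$ have bounded primitives in $y_3$, and they form bounded sets. For $1$-periodic words they are arcs on $\T^3$. This proves the claims.

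Two profiles with the same law are $L^2$-limits of step functions with equal steps and the same list of rational values. This gives (1). In (2) we can take a list with zero sum, so by (L3) we may assume that $W$ and $W'$ are such step functions, with $N_0$ steps. Let $B$ be a large integer. On an interval of length $B$ the function $W(sy_3+\theta)$ has $O(B)$ discontinuities, and each of its $N_0$ steps occupies a total length $B/N_0+O(1)$. So, outside a set of measure $O(1)$ in each block of length $B$, it agrees with a word with $h=1/(N_0B)$ in which each step is repeated $B^2$ times. The same holds for $W'$, and (2) follows from (L3) as $B\to\infty$.
\end{proof}

\begin{lemma}\label{L:periodic}
If $W,W'$ are bounded profiles with zero mean and $W(x_3)\leads W'(x_3)$, then the pair $(W(y_3),W'(y_3))$ is linked.
\end{lemma}

\begin{proof}
Take a chain of small cost, with arcs $u^j$ of momenta $c_j$. Replace $u^j$ by $u^j(t,y+a_j+c_jt)-c_j$, where $a_1=0$ and $a_{j+1}=a_j+c_jT_j$. The new arcs are periodic with zero mean, the jumps do not increase, and the chain ends at a translate of $W'$. Lemma~\ref{L:perm}(2) removes the translation.
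\end{proof}

\subsection{Collisions of layers}
Permutations do not change the law. To change it we need the pressure, and we use a stationary flow in which two opposite streams make U-turns. Let $V$ be the $1$-periodic function equal to $1$ on $(-\frac1{12},\frac1{12})$, to $-1$ on $(\frac5{12},\frac7{12})$, and to $0$ on the rest of the period.

\begin{lemma}\label{L:collision}
If $b,b'\in\R^2$ and $|b|=|b'|$, then the pair $(V(y_3)b,V(y_3)b')$ is linked.
\end{lemma}

\begin{proof}
For $b'=-b$ this is Lemma~\ref{L:perm}(2). Otherwise, by (L1), we may assume that $b=e_1+\kappa e_2$ and $b'=e_1-\kappa e_2$. Put $V_k(x)=s(x_1)V(kx_3)$, where $s=1$ on $(0,\frac12)$ and $s=-1$ on $(\frac12,1)$.

Take the plane flow of Lemma~\ref{L:uturn} in Appendix~\ref{app:uturn} with $L=6k$, and shrink it by the factor $12k$. We get a smooth stationary flow on $\T^2$, in the variables $(x_1,x_3)$, which is $o(1)$-close in $L^2$ to $V_ke_1$ as $k\to\infty$. Its flow map at time $\frac12$ carries $V_k$ to $-V_k+o(1)$. Add to it a passive component along $e_2$ which is initially a smooth $L^2$-approximation of $\kappa V_k$. This single arc shows that $d(V_kb,V_kb')\to0$.

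By Lemma~\ref{L:perm}(2), the set formed by the pairs $(Vb,Vb)$ and $(Vb,-Vb)$ is linked. Lemma~\ref{L:patch}, with $v=0$ and $\la=k$, then gives $d(V(kx_3)b,V_kb)\to0$. In the same way $d(V_kb',V(kx_3)b')\to0$. As $V(k\,\cdot)$ and $V$ have the same law, Lemma~\ref{L:perm}(1) yields $V(x_3)b\leads V(x_3)b'$. We conclude by Lemma~\ref{L:periodic}.
\end{proof}

\begin{proposition}\label{P:shear}
If the shear flows $W(x_3)$ and $W'(x_3)$ have the same energy and momentum, then $W(x_3)\leads W'(x_3)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:perm}(1), the number $d(W(x_3),W'(x_3))$ depends only on the laws of $W$ and $W'$. So $\leads$ is a transitive relation between laws, and it is closed for the quadratic Wasserstein distance.

Let $c,b,b'\in\R^2$ with $|b|=|b'|$. Let $v$ be a smooth shear flow equal to $c$ in the slab $\{0<x_3<6t\}$. Apply Lemma~\ref{L:patch} with the pair $(Vb,Vb')$ in the cubes inside the slab and $(0,0)$ in the others. The translation by $Tc$ has no effect, and the cubes meeting the boundary of the slab have negligible volume. Letting $\la\to\infty$ we obtain
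\begin{equation}\label{catalyst}
\mu+t(\delta_{c+b}+\delta_{c-b}+4\delta_c)\ \leads\ \mu+t(\delta_{c+b'}+\delta_{c-b'}+4\delta_c),
\end{equation}
where $\mu$ is the law of $v$ outside the slab. By density, $\mu$ may be any measure of mass $1-6t$ with a finite second moment.

The mass at $c$ is not consumed in~\eqref{catalyst}. So we can mix a given law with an arbitrarily small mass at $c$, apply~\eqref{catalyst} finitely many times to small portions, and remove that mass again. By closedness,
\begin{equation}\label{binary}
\mu+t(\delta_{c+b}+\delta_{c-b})\ \leads\ \mu+t(\delta_{c+b'}+\delta_{c-b'})
\end{equation}
whenever the total mass is one.

Now consider laws $\frac1N\sum\delta_{w_i}$. By~\eqref{binary} we may rotate the relative velocity of any two of the $w_i$, as in Kac's model of a gas~\cite{Kac}. The configurations $(w_i)$ related to a given one in both directions form a compact set, invariant under these collisions. Choose a point of this set that maximizes $w_1\cdot e_1$. Then each $w_1-w_j$ is a non-negative multiple of $e_1$, for otherwise a collision would increase $w_1\cdot e_1$. If $w_j\ne w_k$ with $j,k>1$, a collision of $w_j$ and $w_k$ would produce another maximizer without this property. So $w_2=\dots=w_N$, and the maximizer is determined by $N$, the energy and the momentum. This proves the proposition for such laws. They are dense among the laws with given energy and momentum.
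\end{proof}

\subsection{A uniform statement}
A \emph{compact family of shear flows} is a set of fields $W(\xi\cdot y+\theta)$ on $\R^3$ with $\av W=0$ and $W\cdot\xi=0$, where $W$ lies in a compact subset of $C(\T;\R^3)$, $\xi$ lies in a compact subset of $\R^3\setminus\{0\}$, and $\theta\in\R$ is arbitrary. The energy of such a flow is $\frac12\av{|W|^2}$.

\begin{proposition}\label{P:uniform}
In a compact family of shear flows, the set of all pairs with equal energies is linked.
\end{proposition}

\begin{proof}
For orthogonal unit vectors $n,e$ put $C_{a,n,e}(y)=a\cos(2\pi n\cdot y)e$. We first link each flow $U$ of the family to the flows $C_{a,n,e}$ of the same energy, where $n=\xi/|\xi|$ and $e\perp n$ is arbitrary. In the frame $(e,n\times e,n)$ the profiles lie in a compact set. By (L1) and (L3) it suffices to treat a finite net of smooth profiles with $n=e_3$ and $e=e_1$, and by (L4) a single profile $W$. Lemma~\ref{L:perm}(2) links the flows $W(sy_3+\theta)$ to $W(y_3)$. Proposition~\ref{P:shear} and Lemma~\ref{L:periodic} link $W(y_3)$ to the cosine. The reversed pairs are linked too, by the same argument for $-U$ and (L1).

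It remains to link $C_{a,n,e}$ to $C_{a,n',e}$, for bounded $a$ and $e\perp n,n'$. Passing through an intermediate direction, we may assume that the angle between $n$ and $n'$ lies in $[\frac\pi4,\frac{3\pi}4]$. Put $\alpha=n\cdot y$ and $\beta=n'\cdot y$, and let $\tau,\tau'$ be the basis of $e^\perp$ dual to $n,n'$. Let $g$ be a smooth $1$-periodic function with zero mean such that $g(\beta)-\beta\in\Z$ outside a fraction $\delta$ of the period. The fields
\[
-\sigma g(\beta)\tau+a\cos2\pi\big(\alpha+\sigma tg(\beta)\big)\,e,\qquad
\sigma g(\alpha)\tau'+a\cos2\pi\big(\alpha+\beta-\sigma tg(\alpha)\big)\,e
\]
are solutions with zero pressure on $0\le t\le1/\sigma$. They have zero mean and are periodic for a compact set of lattices, so they form bounded sets. They lead from $C_{a,n,e}$ to $C_{a,n',e}$ with three jumps $O(\sqrt\delta+\sigma)$.
\end{proof}

\section{Laminates and subsolutions}\label{S:lam}

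\subsection{Macroscopic states}
A \emph{state} is a pair $z=(v,\rho)$, where $v\in\SVect(\T^3)$ and $\rho$ is a positive continuous function, the energy density of the oscillations. Its energy is $\int(\frac12|v|^2+\rho)$ and its momentum is $\int v$. A sequence $u_\la$ is a \emph{laminate} of $z$ if
\[
\Big\|u_\la-v-\sum_Q1_Q\,U_Q(\la x)\Big\|\to0\qquad(\la\to\infty),
\]
where the $U_Q$ belong to one compact family of shear flows and $U_Q$ has energy $\rho(x_Q)$. An example is
\[
\Lambda_\la z=v+2\sqrt\rho\,\cos(2\pi\la x_3)\,e_1 .
\]
Proposition~\ref{P:uniform} and Lemma~\ref{L:patch} give
\begin{equation}\label{reset}
d(u_\la,u'_\la)\to0\quad\text{for any two laminates $u_\la,u'_\la$ of the same state.}
\end{equation}
Here we compensate for the translations $Tv(x_Q)$ in Lemma~\ref{L:patch} in advance. This is possible because a compact family contains all the translates of its members. We define
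\[
D(z,z')=\limsup_{\la\to\infty}d(\Lambda_\la z,\Lambda_\la z').
\]
By~\eqref{reset}, any other laminates of $z$ and $z'$ give the same number. The function $D$ satisfies the triangle inequality, and
\begin{equation}\label{Dcont}
D(z,z')\le m\big(\|v-v'\|+2\|\rho-\rho'\|_{L^1}^{1/2}\big).
\end{equation}

\subsection{Evolution for a short time}
For a real-analytic function on $\T^3$ we denote by $|\cdot|_s$ the supremum of its holomorphic extension to the strip $\{|{\rm Im}\,x_i|<s,\ i=1,2,3\}$. Given a symmetric tensor field $R$ and a vector field $q$, put
\[
\cV(z;R,q)=\big(-\PP\diver(v\otimes v+R),\ -\diver(\rho v+q)-R:\nabla v\big).
\]
Adding a scalar multiple of the identity, even a non-constant one, to $R$ does not change $\cV$. The next result is proved in Appendix~\ref{app:CK}.

\begin{proposition}\label{P:step}
There is an absolute constant $\gamma$ and, for each $B\ge1$, a constant $C$ with the following property. Let $0<\Delta<s\le1$ and $j\in\{1,2,3\}$. Let $v\in\SVect(\T^3)$, and let $W(x,\theta)\perp e_j$ be a real trigonometric polynomial in $\theta$ of degree at most $B$ with $\av W=0$. Assume that $v$ and the coefficients of $W$ are bounded by $B$ in $|\cdot|_s$. Put
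\[
\rho=\tfrac12\av{|W|^2},\qquad R=\av{W\otimes W},\qquad q=\tfrac12\av{|W|^2W},\qquad z=(v,\rho),
\]
and assume that $\rho\ge1/B$. Then for $0\le\tau\le\Delta^\gamma/C$ there is a state $z'$, with the same energy and momentum as $z$, such that
\[
D(z,z')=0,\qquad |z'-z-\tau\cV(z;R,q)|_{s-\Delta}\le C\Delta^{-\gamma}\tau^2 .
\]
\end{proposition}

We shall need profiles with prescribed moments. Matrices are measured in the Euclidean norm.

\begin{lemma}\label{L:profile}
Let $B\ge1$. Consider the compact set of triples $(\rho,S,q)$ with $1/B\le\rho\le B$, $S$ a traceless symmetric $2\times2$ matrix with $|S|\le\rho/4$, and $q\in\R^2$ with $|q|\le B$. There is an $\R^2$-valued trigonometric polynomial $W(\theta;\rho,S,q)$ of fixed degree, whose coefficients extend holomorphically to a neighbourhood of this set, such that
\[
\av W=0,\qquad\av{W\otimes W}=\rho I+S,\qquad\av{|W|^2W}=2q .
\]
\end{lemma}

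\begin{proof}
Let $f_1=\sqrt{2/n}\sum_{l=10n+1}^{11n}\cos2\pi l\theta$. The part of $f_1^2$ with frequencies above $20n$ has $L^2$ norm $\kappa\ge c\sqrt n$. Let $f_2$ be this part divided by $\kappa$. Let $f_3$ and $f_4$ be the normalized cosine and sine of frequency $100n$. These four functions are orthonormal. By inspection of the frequencies, all the means $\av{f_if_jf_k}$ vanish except $\av{f_1^2f_2}=\kappa$.

Take $W=\sum a_if_i$ with $a_1=\frac12\sqrt\rho\,e_1$. The last condition becomes the linear equation $\kappa\big(|a_1|^2a_2+2(a_1\cdot a_2)a_1\big)=2q$, which determines $a_2=O(1/\kappa)$. For large $n$ the matrix $\rho I+S-a_1\otimes a_1-a_2\otimes a_2$ is positive definite. We let $a_3,a_4$ be the columns of its square root.
\end{proof}

\subsection{Following a subsolution}

\begin{proposition}\label{P:follow}
Let $z_*=(v_*,\rho_*)$ be a curve of states, $S_*$ a curve of traceless symmetric tensor fields, and $q_*$ a curve of vector fields, defined for $0\le t\le T$. Assume that they are smooth in $t$ with values in the space of real-analytic functions bounded in some strip, and that
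\[
\p_tz_*=\cV(z_*;S_*,q_*),\qquad |S_*|\le\rho_*/20 .
\]
Then $D(z_*(0),z_*(T))=0$.
\end{proposition}

\begin{proof}
The energy and the momentum of $z_*(t)$ are constant. Below, $C$ and $\gamma$ depend only on the given curves and may increase from line to line.

For a traceless symmetric $S$, a vector $q$, and $\{j,k,l\}=\{1,2,3\}$, put
\begin{gather*}
S^j=(S_{kk}-S_{ll})(e_k\otimes e_k-e_l\otimes e_l)+3S_{kl}(e_k\otimes e_l+e_l\otimes e_k),\\
q^j=\tfrac32\big(q-(q\cdot e_j)e_j\big).
\end{gather*}
These objects live in the plane $e_j^\perp$, their averages over $j$ are $S$ and $q$, and $|S^j|\le3|S|$. So Lemma~\ref{L:profile}, with a suitable $B$, applies to $(\rho_*,S_*^j,q_*^j)$. Choose $s_0\le1$ so small that the values of these triples on the strip of width $s_0$ stay in a compact subset of the domain of holomorphy.

\smallskip
\emph{Claim.} Let $s_0/2\le s-\Delta<s\le s_0$ and $0\le t<t+\tau\le T$. Let $z=(v,\rho)$ be a state with the same energy and momentum as $z_*$, and suppose that
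\[
\tau\le\Delta^\gamma/C,\qquad |z-z_*(t)|_s\le\tau\Delta^\gamma/C .
\]
Then there is a state $z'$, with the same energy and momentum, such that
\[
D(z,z')=0,\qquad |z'-z_*(t+\tau)|_{s-\Delta}\le C\Delta^{-\gamma}\tau^2 .
\]

To prove the claim, we evaluate the starred quantities at time $t$, and use the errors of $z$ to correct the stress and the flux. The field $r=v-v_*$ is divergence-free and has zero mean. Let $\nabla^{-1}$ denote the gradient of the inverse Laplacian, acting on functions with zero mean, and put
\[
S'=\tfrac1\tau\big(\nabla^{-1}r+(\nabla^{-1}r)^T\big),\qquad
q'=\nabla^{-1}\Big(\tfrac1\tau(\rho-\rho_*)-S':\nabla v_*-\mu\Big),
\]
where the constant $\mu$ makes the last bracket have zero mean. Then $S'$ is traceless and symmetric, and $\diver S'=r/\tau$. Since $z$ and $z_*$ have the same energy,
\[
\mu=\frac1\tau\int\big(\rho-\rho_*+r\cdot v_*\big)=-\frac{\|r\|^2}{2\tau}=O(\tau).
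\]
With $S=S_*+S'$ and $q=q_*+q'$ we have
\begin{equation}\label{feedback}
\cV(z_*;S,q)=\p_tz_*-\tfrac1\tau(z-z_*)+(0,\mu).
\end{equation}
By our assumptions, $S'$ and $q'$ are as small as we wish in $|\cdot|_{s-\Delta/5}$.

Now apply Proposition~\ref{P:step} three times in succession, for $j=1,2,3$, each time with duration $\tau/3$ and loss $\Delta/5$. At the $j$-th step use the profile of Lemma~\ref{L:profile} in the plane $e_j^\perp$, formed with the current density and with $S^j$, $q^j$. The intermediate states are within $C\Delta^{-\gamma}\tau$ of $z$, so the hypotheses hold at each step. The average of the three stresses is $\frac23\rho I+S+O(\Delta^{-\gamma}\tau)$, and $\cV$ is affine in $(R,q)$. Hence the final state satisfies $D(z,z')=0$ and
\[
z'=z+\tau\cV(z_*;S,q)+O(\Delta^{-\gamma}\tau^2)\quad\text{in }|\cdot|_{s-\Delta}.
\]
Together with~\eqref{feedback} and Taylor's formula for $z_*$, this proves the claim.

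\smallskip
We iterate the claim, starting from $z_0=z_*(t_0)$, with
\[
\Delta_n=2^{-n-2}s_0,\qquad\tau_n=\tau_0^{(3/2)^n},\qquad t_{n+1}=t_n+\tau_n .
\]
If $\tau_0$ is small, independently of $t_0$, then for all $n$
\[
\tau_n\le\Delta_n^\gamma/C,\qquad C\Delta_n^{-\gamma}\tau_n^2\le\tau_{n+1}\Delta_{n+1}^\gamma/C .
\]
So the iteration continues indefinitely, provided that $t_\infty=t_0+\sum\tau_n\le T$. It gives states $z_n$ with $D(z_0,z_n)=0$ which converge uniformly to $z_*(t_\infty)$. By~\eqref{Dcont}, $D(z_*(t_0),z_*(t_\infty))=0$. As $\tau_0$ varies, $t_\infty-t_0$ takes all sufficiently small positive values. Finitely many such intervals cover $[0,T]$.
\end{proof}

\section{Proof of Theorems~\ref{T:integrals} and~\ref{T:main}}\label{S:proof}

We first construct a curve to which Proposition~\ref{P:follow} applies, and then use it to join every field to the same oscillating flow.

\medskip
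\noindent{\bf Step 1:} The initial oscillations carry very little energy, so only a very small stress is available at first. We show that such a stress suffices to keep the mean flow smooth until it has lost its energy. The idea is to concentrate the stress where the strain is largest.

\begin{lemma}\label{L:brake}
Let $u_0\in\SVect(\T^3)$ be a trigonometric polynomial with momentum $c$, and let $\eps,\kappa\in(0,1)$. There are smooth curves $v(t)$, $S(t)$, $0\le t\le T$, of trigonometric polynomials of bounded degree, with $\diver v=0$ and $S$ traceless and symmetric, such that $E(v(t))$ is non-increasing and
\begin{gather*}
\p_tv=-\PP\diver(v\otimes v+S),\qquad\|S(t)\|_{L^1}\le2\kappa,\\ v(0)=u_0,\qquad\|v(T)-c\|\le2\eps .
\end{gather*}
\end{lemma}

\begin{proof}
Let $\cJ$ be the convolution with an even non-negative trigonometric polynomial of integral one and first absolute moment at most $\delta$. Put $w=\cJ v$, and let $Y$ be the symmetric part of $\nabla w$. Choose an integer $n$ so large that $\|Y\|_{L^\infty}\le2\|Y\|_{L^{2n}}$ on the finite-dimensional range of $\cJ$. Define
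\[
\Psi=\Big(\int(1+|Y|^2)^n\Big)^{1/2n},\qquad\Sigma=\Psi^{1-2n}(1+|Y|^2)^{n-1}Y .
\]
H\"older's inequality gives $\|\Sigma\|_{L^1}\le1$ and $\int\Sigma:Y\ge\Psi-1$. We solve the finite-dimensional equation
\[
\p_tv=-\PP\diver\cJ(w\otimes w-\kappa\Sigma),\qquad v(0)=u_0 .
\]
Since $\frac d{dt}E(v)=-\kappa\int\Sigma:Y$, the solution is global, and $\int_0^\infty(\Psi-1)\,dt\le E(u_0)/\kappa$. We have $\Psi^2\ge1+\|Y\|^2\ge1+\|w-c\|^2$. So $\|w(T)-c\|\le\eps$ at some time $T\le T_1$, where $T_1$ depends only on $E(u_0)$, $\kappa$ and $\eps$. We also have $\|Y\|_{L^\infty}\le2\Psi$, so
\[
\int_0^{T_1}\|Y\|_{L^\infty}\,dt\le2T_1+2E(u_0)/\kappa .
\]
The map $Y\mapsto(1+|Y|^2)^{n-1}Y$ is monotone, and therefore $\p_i\Sigma:\p_iY\ge0$. It follows that
\[
\tfrac12\tfrac d{dt}\|\nabla v\|^2\le-\sum_i\int Y\p_iw\cdot\p_iw\le\|Y\|_{L^\infty}\|\nabla v\|^2 .
\]
Thus $\|\nabla v\|$ is bounded on $[0,T_1]$ independently of $\delta$ and $n$. Consequently $\|w-v\|$ and $\|\cJ(w\otimes w)-v\otimes v\|_{L^1}$ are $O(\delta)$ on this interval. We take $\delta$ small and let $S$ be the traceless part of $\cJ(w\otimes w)-v\otimes v-\kappa\cJ\Sigma$.
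\end{proof}

\noindent{\bf Step 2:} For $u_0\in\SVect(\T^3)$ with momentum $c$, put
\[
\bar\rho=E(u_0)-\tfrac12|c|^2,\qquad u^\la=c+2\sqrt{\bar\rho}\,\cos(2\pi\la x_3)\,e_1 .
\]
We claim that
\begin{equation}\label{melt}
d(u_0,u^\la)\to0\qquad\text{as }\la\to\infty .
\end{equation}
By~\eqref{dprop} we may assume that $u_0$ is a trigonometric polynomial. Apply Lemma~\ref{L:brake} with $\kappa=\eps^2/100$. Put $H(t)=\eps^2+E(u_0)-E(v(t))\ge\eps^2$ and
\[
\rho=20(|S|^2+\kappa^2)^{1/2}+\beta(t),
\]
where $\beta(t)$ is determined by $\int\rho=H(t)$. The first term has integral at most $60\kappa$, so $\beta>0$ and $|S|\le\rho/20$. By compactness, $\rho$ is analytic in a fixed strip. Since $H'=-\int S:\nabla v$, the function $\p_t\rho+\diver(\rho v)+S:\nabla v$ has zero mean. We write it as $-\diver q$, with $q$ a gradient. Then $z=(v,\rho)$ satisfies the hypotheses of Proposition~\ref{P:follow}, and so $D(z(0),z(T))=0$.

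At the initial time $\int\rho=\eps^2$, so $\|u_0-\Lambda_\la z(0)\|\le2\eps$. At the final time $\|v-c\|\le2\eps$ and $\|\rho-\bar\rho\|_{L^1}\le C\eps^2$, so $\|\Lambda_\la z(T)-u^\la\|\le C\eps$. Hence $\limsup_\la d(u_0,u^\la)\le Cm(\eps)$ with an absolute constant $C$. This proves~\eqref{melt}.

\medskip
\noindent{\bf Step 3:} Let $u_0$ and $u_1$ be as in Theorem~\ref{T:main}. Applying~\eqref{melt} to $-u_1$ and reversing time, we get $d(2c-u^\la,u_1)\to0$. The sequences $u^\la$ and $2c-u^\la$ are laminates of the same state if $\bar\rho>0$, and they coincide if $\bar\rho=0$. So by~\eqref{reset} there is a chain of arbitrarily small cost from $u_0$ to $u_1$ that passes through $u^\la$, for a large $\la$.

The field $u^\la$ generates the time-periodic solution $u^\la(x-ct)$, so we can prolong this chain by any number of periods. Multiplying all the arcs by a factor $\alpha$ divides the duration by $\alpha$. In this way we obtain every large duration $T$, with $\alpha\to1$ as $T\to\infty$. The cost of the resulting chain from $u_0$ to $u_1$ then tends to the original cost. Theorem~\ref{T:main} is proved.

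\begin{proof}[Proof of Theorem~\ref{T:integrals}]
Let $u_0,u_1$ have the same energy and momentum. The set $\{u\in\SVect(\T^3):\|u\|\le\|u_0\|+1\}$ is convex, so there is a modulus $m$ such that $|F(u)-F(u')|\le m(\|u-u'\|)$ on it. A chain from $u_0$ to $u_1$ of cost $\eps<1$ stays in this set, because $m(r)\ge r$. Hence $F(u_1)\le F(u_0)+\eps$. By Theorem~\ref{T:main}, $F(u_1)\le F(u_0)$, and the roles of $u_0$ and $u_1$ can be exchanged.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:force}]
Along a forced solution with momentum $c(t)$ we have $\dot c=\int f$ and $\big|\frac d{dt}\|u-c\|\big|\le\|f-\int f\|$. This gives the lower bound.

For the upper bound fix $g\in\SVect(\T^3)$ with zero mean and $\|g\|=1$. By Theorem~\ref{T:main} with $m(r)=r$, there is a chain from $u_0$ to $c_0+r_0g$ and a chain from $c_1+r_1g$ to $u_1$, both of arbitrarily small cost. We join them by a single jump, whose size is the asserted value. Finally, we prolong the arcs slightly and replace each jump by a smooth convex interpolation over a time interval of length $\delta$. The force needed for a jump of size $\eps_j$ has $L^1_tL^2_x$ norm $\eps_j+O(\delta)$.
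\end{proof}

\appendix

\section{A stationary flow with U-turns}\label{app:uturn}

Let $\Omega=[0,L]\times[0,6]$, with coordinates $(x,y)$. Put $\psi_0(y)=\min(y,1,6-y)$ and $V_0=\psi_0'$.

\begin{lemma}\label{L:uturn}
For each large $L$ there is a smooth stationary solution $(\p_y\psi,-\p_x\psi)$ of the 2D Euler equation on $\R^2$, with $\psi$ odd under the reflection in each side of $\Omega$, whose flow $\Phi_t$ satisfies
\[
\frac1L\int_\Omega|\nabla\psi-\nabla\psi_0|^2+\frac1L\int_\Omega|V_0\circ\Phi_L+V_0|^2\to0\qquad(L\to\infty).
\]
\end{lemma}

\begin{proof}
Put $\delta=1/L$. Let $G$ be a smooth even function with values in $[0,\frac12]$, equal to $\frac12$ on $[0,1-\delta]$ and to $0$ on $[1,\infty)$. Let $\psi$ minimize $\int_\Omega\big(\frac12|\nabla\psi|^2+G(\psi)\big)$ in $H^1_0(\Omega)$. By truncation and Steiner symmetrization we may assume that $0\le\psi\le1$, and that $\psi$ is symmetric about $x=L/2$ and non-decreasing in $x$ for $x<L/2$. The odd extension of $\psi$ solves $\p_x^2\psi+\p_y^2\psi=G'(\psi)$. So it is smooth and defines a stationary flow. The test function $\min(\psi_0,x,L-x)$ shows that the minimum is at most $2L+C$.

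For a non-negative $\varphi\in H^1_0(0,6)$ put $j(\varphi)=\int_0^6\big(\frac12\varphi'^2+G(\varphi)\big)$. If $\max\varphi<1-\delta$, then $j(\varphi)\ge3$. Otherwise, completing squares, we get
\[
j(\varphi)\ge2(1-\delta)+\tfrac12\|\varphi'-\sigma_\varphi\|_{L^2}^2 .
\]
Here $\sigma_\varphi$ equals $1$ before the first point where $\varphi=1-\delta$, equals $-1$ after the last such point, and vanishes in between. In particular $j\ge2-2\delta$, and $\varphi\to\psi_0$ in $H^1$ whenever $j(\varphi)\to2$ and $\delta\to0$. The bound on the minimum now implies that $\frac1L\int_\Omega|\p_x\psi|^2\to0$ and that the mean over $x$ of $|j(\psi(x,\cdot))-2|$ tends to zero. This gives the first limit. It also shows that $\psi(x,\cdot)$ is uniformly close to $\psi_0$ for most $x$.

Fix a small $\eta>0$ and let $Z$ be the union of the end zones $\{x<\eta L\}$ and $\{x>(1-\eta)L\}$. By the monotonicity in $x$, for large $L$ we have $\psi(x,3)>1-\eta$ outside $Z$. The set $Z'=Z\cup\{|\psi-\psi_0|>\eta\}$ occupies a fraction at most $3\eta$ of $\Omega$. The flow preserves $\Omega$ and its area. So, apart from a fraction $O(\sqrt\eta)$ of the initial points, a trajectory on $[0,L]$ starts and ends outside $Z'$, spends a time at most $\sqrt\eta L$ in $Z'$, and satisfies $\int_0^L|\dot x-V_0(y)|\,dt\le\eta L$.

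Consider such a trajectory that starts in $\{\psi_0<1-3\eta\}$, at a distance at least $\eta^{1/4}L$ from both ends. On it $\psi<1-2\eta$. Hence it can cross the line $y=3$ only inside $Z$, and $V_0(y)={\rm sign}(3-y)$ whenever it is outside $Z'$. Thus, up to a total error $O(\sqrt\eta L)$, it moves with unit speed to the right in the lower half of $\Omega$ and to the left in the upper half. It changes halves only in the end zones, where it spends little time. Therefore $x(t)$ follows the unit speed billiard in $[0,L]$, with an error $O(\sqrt\eta L)$. At time $L$ it has been reflected exactly once, so $V_0\circ\Phi_L=-V_0$ at its initial point.

As $\eta\to0$, these initial points fill the set $\{V_0\ne0\}$ up to an arbitrarily small fraction. By area preservation, most of $\{V_0=0\}$ is then mapped into itself. This gives the second limit.
\end{proof}

\section{The exact evolution of a laminate}\label{app:CK}

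Here we prove Proposition~\ref{P:step}, taking $j=3$. We use the material layers as coordinate surfaces, as is done for hydrostatic flows~\cite{Br}. Only derivatives along the layers then appear, so that, as for analytic vortex sheets~\cite{SSBF}, the lifespan does not depend on the oscillations across them.

\medskip
\noindent{\it Step 1} (The equations). Write $x=(x_\hh,x_3)$ and $u=(u_\hh,u_3)$. Let the material surfaces be $x_3=\zeta(t,x_\hh,a)$, with $\zeta=a$ at $t=0$, and use $y=(x_\hh,a)$ as coordinates. Put
\[
J=\p_a\zeta,\qquad g=\nabla_\hh\zeta,\qquad w=u_3-u_\hh\cdot g,
\]
and define the matrix $M=M(J,g)$ by $Mu=(Ju_\hh,w)$. The Euler equation is equivalent to $\p_t\zeta=w$ together with
\begin{equation}\label{system}
\begin{gathered}
\p_tJ=-\diver_\hh(Ju_\hh),\qquad\p_tg=\nabla_\hh w,\\
\p_tu=-u_\hh\cdot\nabla_\hh u-J^{-1}M^T\pi,
\end{gathered}
\end{equation}
where $\pi=\nabla_yp$ and $\diver_y(Mu)=0$. We have $\p_t(Mu)=N-G\pi$, where
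\[
G=J^{-1}MM^T,\qquad N=(\p_tM)u-M(u_\hh\cdot\nabla_\hh u).
\]
In $N$ we substitute $\p_tJ$ and $\p_tg$ from~\eqref{system}. Let $\Pi$ be the orthogonal projection onto gradients. If $G$ is close to $I$, the constraint $\Pi(Mu)=0$ is propagated by the choice
\begin{equation}\label{pressure}
\pi=\big(I+\Pi(G-I)\big)^{-1}\Pi N .
\end{equation}
So $Y=(u,J,g)$ solves a closed system, which is linear in $\nabla_\hh Y$ and involves no other derivatives, except inside $\Pi$.

\medskip
\noindent{\it Step 2} (A uniform lifespan). We let $Y$ depend on an extra variable $\theta\in\T$, and work in the Banach algebras $X_s$ with norms
\[
\|f\|_{X_s}=\sum_{k\in\Z^3,\,l\in\Z}|\hat f(k,l)|\,e^{2\pi s(|k_1|+|k_2|+|k_3|)+|l|}.
\]
Replace $\Pi$ by the Fourier multiplier $\Pi_\la$ that projects onto the vector $k+\la le_3$, and vanishes if this vector does. The restriction to $\theta=\la a$ respects products and $\nabla_\hh$, and turns $\Pi_\la$ into $\Pi$. The operators $\Pi_\la$ have norm at most one on $X_s$. They converge strongly to the multiplier $\Pi_\infty$ that projects onto $k$ if $l=0$ and onto $e_3$ if $l\ne0$. For $\la\le\infty$ we take the data
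\[
J=1,\qquad g=0,\qquad u=(I-\Pi_\la)(v+W).
\]
Note that $\Pi_\infty(v+W)=0$. In $X_{s-\Delta/4}$ the initial velocity is bounded by $B_1=C\Delta^{-3}$.

We use the abstract Cauchy--Kovalevskaya theorem~\cite{Nir,Nis}, with complex time. Suppose that $\mathcal F$ maps the ball $\|Y-Y_0\|_{X_s}<r$ holomorphically into $X_{s'}$ for all $s'<s\le s_1$, and that
\[
\|\mathcal F(Y)-\mathcal F(Y')\|_{X_{s'}}\le\frac{C_0\|Y-Y'\|_{X_s}}{s-s'},\qquad\|\mathcal F(Y_0)\|_{X_{s'}}\le\frac{C_0}{s_1-s'}.
\]
Then the problem $\dot Y=\mathcal F(Y)$, $Y(0)=Y_0$ has a solution that is holomorphic for $|t|<c(s_1-s)$ with values in that ball of $X_s$, where $c>0$ depends only on $C_0$ and $r$.

After dividing the velocity by $B_1$ and rescaling time, the system \eqref{system}--\eqref{pressure} satisfies these conditions with absolute constants, the inverse in~\eqref{pressure} being a Neumann series. We obtain solutions $Y_\la$, $\la\le\infty$, which are holomorphic for $|t|<c\Delta/B_1$ with values in $X_{s-\Delta/2}$. They are bounded uniformly in $\la$, with $u_\la=O(B_1)$ and with $J_\la-1$ and $g_\la$ small. Each Taylor coefficient of $Y_\la$ at $t=0$ is obtained from the data by finitely many products, derivatives and applications of $\Pi_\la$. So these coefficients converge, and by Cauchy's estimates $Y_\la\to Y_\infty$ in $X_{s'}$ for $s'<s-\Delta/2$, locally uniformly in $t$.

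Put $\zeta_\la=a+\int_0^tw_\la\,dt$. For finite $\la$ and real $t$ the restriction to $\theta=\la a$, which we denote by an upper index $\la$, satisfies $\p_a\zeta^\la=J^\la>0$ and $\nabla_\hh\zeta^\la=g^\la$. It therefore defines an arc $u^\la$ on $\T^3$.

For $\la=\infty$ the constraint says that $w_\infty$ does not depend on $\theta$ and that $\diver_y\av{Mu}=0$. Hence $\zeta_\infty$ and $g_\infty$ do not depend on $\theta$, and $\p_a\zeta_\infty=\av{J_\infty}$. At the point $x=(x_\hh,\zeta_\infty(t,y))$ we define
\[
v(t,x)=\frac{\av{J_\infty u_\infty}}{\av{J_\infty}},\qquad
\rho(t,x)=\frac{\av{J_\infty|u_\infty-v|^2}}{2\av{J_\infty}},\qquad z(t)=(v(t),\rho(t)).
\]
We have $\zeta_\infty-a=O(B_1|t|)$. So, after reducing $c$, the contraction principle allows us to solve $\zeta_\infty=x_3$ for $a$ when $x$ lies in the strip of width $s-\Delta$. Thus $z(t)$ extends holomorphically to $|t|<c\Delta/B_1$, with $|z(t)|_{s-\Delta}\le CB_1^2$. Cauchy's estimates in $t$ give, for $0\le\tau\le\Delta^{14}/C$, that $\rho(\tau)>0$ and
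\begin{equation}\label{taylor}
|z(\tau)-z(0)-\tau\,\p_tz(0)|_{s-\Delta}\le C\Delta^{-14}\tau^2 .
\end{equation}

\medskip
\noindent{\it Step 3} (The solution remains a laminate). Fix a real $t\in[0,\tau]$ and a cube $Q$. Let $y_Q$, with last coordinate $a_Q$, be the point mapped to $x_Q$. The change of variables $y\mapsto x$ is bi-Lipschitz uniformly in $\la$. The function $g^\la$ is uniformly Lipschitz, because $\p_ag^\la=\nabla_\hh J^\la$. Hence on $Q$
\[
\big(-g^\la(y_Q),1\big)\cdot(x-x_Q)=\int_{a_Q}^aJ_\la(y_Q,\la a')\,da'+O(\la^{-4/3}).
\]
Put
\[
\xi_Q=\frac{(-g^\la(y_Q),1)}{\av{J_\la(y_Q,\cdot)}},\qquad
H_\la(\theta)=\int_0^\theta\frac{J_\la(y_Q,\theta')}{\av{J_\la(y_Q,\cdot)}}\,d\theta' .
\]
The function $H_\la$ is the lift of a diffeomorphism of $\T$. The previous identity says that $H_\la(\la a)=\la\xi_Q\cdot x+\theta_Q+o(1)$ for a constant $\theta_Q$. Since $Y_\la\to Y_\infty$, we conclude that
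\[
u^\la(t,x)=u_\infty\big(y_Q,H_\infty^{-1}(\la\xi_Q\cdot x+\theta_Q)\big)+o(1),
\]
uniformly in $Q$ and $x\in Q$. The profile on the right has mean $v(t,x_Q)+o(1)$, and its oscillating part has energy $\rho(t,x_Q)+o(1)$. This oscillating part is orthogonal to $(-g_\infty(y_Q),1)$, because $w_\infty$ does not depend on $\theta$. We project it onto $\xi_Q^\perp$ and adjust its amplitude, which changes it by $o(1)$. The resulting shear flows lie in a compact family.

So $u^\la(t)$ is a laminate of $z(t)$; in particular $v(t)$, as a weak limit, is divergence-free. As $u^\la$ is an arc, $D(z(0),z(\tau))=0$, and the energy and momentum of $z(t)$ are constant.

\medskip
\noindent{\it Step 4} (End of the proof). By Step 3, polynomials in $u^\la$ converge weakly to their averages over the profile. The pressure gradient $J^{-1}M^T\pi$ is bounded. So for each $t$ the pressures with zero mean, which converge weakly, converge uniformly. We can therefore pass to the limit in the local conservation laws for momentum and energy. Let $R(t)$ and $q(t)$ be the moments of the oscillating part of the profile, as in Proposition~\ref{P:step}. We obtain
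\begin{gather*}
\p_tv+\diver(v\otimes v+R)+\nabla p=0,\\
\p_t\big(\tfrac12|v|^2+\rho\big)+\diver\big((\tfrac12|v|^2+\rho+p)v+Rv+q\big)=0 .
\end{gather*}
Subtracting from the second equation the product of the first with $v$, we get $\p_tz=\cV(z;R,q)$. At $t=0$ the profile is $W$. So~\eqref{taylor} is the required estimate, with $z'=z(\tau)$ and $\gamma=14$. \qed

\begin{thebibliography}{99}

\bibitem{AS}
A. Agrachev, A. Sarychev, Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing. Comm. Math. Phys. 265 (2006) 673--697.

\bibitem{ABC}
L. Alp\"oge, T. Buckmaster, M.P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations. arXiv:2611.26772.

\bibitem{Au}
J. Auslander, Generalized recurrence in dynamical systems. Contributions to Differential Equations 3 (1964) 65--74.

\bibitem{BKM}
J.T. Beale, T. Kato, A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations. Comm. Math. Phys. 94 (1984) 61--66.

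\bibitem{Br}
Y. Brenier, Homogeneous hydrostatic flows with convex velocity profiles. Nonlinearity 12 (1999) 495--512.

\bibitem{CT}
R. Cardona, F. Torres de Lizaur, Contact type solutions and non-mixing of the 3D Euler equations. arXiv:2312.03514.

\bibitem{Ch}
C. Cheverry, Cascade of phases in turbulent flows. Bull. Soc. Math. France 134 (2006) 33--82.

\bibitem{DS}
C. De Lellis, L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations. Arch. Ration. Mech. Anal. 195 (2010) 225--260.

\bibitem{DM}
R. DiPerna, A. Majda, Oscillations and concentrations in weak solutions of the incompressible fluid equations. Comm. Math. Phys. 108 (1987) 667--689.

\bibitem{Ea}
R. Easton, Chain transitivity and the domain of influence of an invariant set. Lecture Notes in Math. 668, Springer, 1978, 95--102.

\bibitem{EPT}
A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, Helicity is the only integral invariant of volume-preserving transformations. Proc. Natl. Acad. Sci. 113 (2016) 2035--2040.

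\bibitem{Kac}
M. Kac, Foundations of kinetic theory. Proc. Third Berkeley Symp. Math. Statist. Probab., vol. III, 1956, 171--197.

\bibitem{KKP14}
B. Khesin, S. Kuksin, D. Peralta-Salas, KAM theory and the 3D Euler equation. Adv. Math. 267 (2014) 498--522.

\bibitem{KKP20}
B. Khesin, S. Kuksin, D. Peralta-Salas, Global, local and dense non-mixing of the 3D Euler equation. Arch. Ration. Mech. Anal. 238 (2020) 1087--1112.

\bibitem{KMS}
B. Khesin, G. Misio\l ek, A. Shnirelman, Geometric hydrodynamics in open problems. arXiv:2205.01143.

\bibitem{Na91}
N. Nadirashvili, Wandering solutions of the two-dimensional Euler equation. Funct. Anal. Appl. 25 (1991) 220--221.

\bibitem{Ne}
H. Nersisyan, Controllability of 3D incompressible Euler equations by a finite-dimensional external force. ESAIM Control Optim. Calc. Var. 16 (2010) 677--694.

\bibitem{Nir}
L. Nirenberg, An abstract form of the nonlinear Cauchy--Kowalewski theorem. J. Differential Geom. 6 (1972) 561--576.

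\bibitem{Nis}
T. Nishida, A note on a theorem of Nirenberg. J. Differential Geom. 12 (1977) 629--633.

\bibitem{Se}
D. Serre, Les invariants du premier ordre de l'\'equation d'Euler en dimension trois. Physica D 13 (1984) 105--136.

\bibitem{Sh99}
A. Shnirelman, On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid. Journ\'ees \'Equations aux d\'eriv\'ees partielles (1999).

\bibitem{SSBF}
C. Sulem, P.-L. Sulem, C. Bardos, U. Frisch, Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability. Comm. Math. Phys. 80 (1981) 485--516.

\end{thebibliography}
\end{document}
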